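# Dynamical Correlation Functions of Gapped Chains: A Polynomial-Time Approach from Ground-State Matrix Product States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the ground-state dynamical correlation functions of a gapped chain with finitely many phases can be computed, with a proven error, at a cost polynomial in the inverse frequency resolution. Earlier rigorous bounds for this class are exponential. We construct from the ground states a subspace of polynomial dimension that contains, to any prescribed accuracy, all states below a fixed energy. For a single phase the exponent of its dimension is optimal. The method applies to the infinite $S=1$ Heisenberg chain. A gap alone is not sufficient: without the condition on the phases, the problem is BQP-hard.

---

Scattering experiments on a spin chain measure its dynamical structure factor, and resolving thresholds or bound states requires a fine frequency resolution $\eta$. Pang, Akhlaghpour and Jarrell [1] proposed to obtain this function from static data. They computed five moments with the density matrix renormalization group (DMRG) [2] and reconstructed the spectrum by maximum entropy. The reconstruction has no error bound. Lanczos and correction-vector methods [3], real-time evolution and Chebyshev expansions [4] have since become standard. They work well in practice, but the best general guarantees known to us cost $e^{O(t)}$ for an evolution time $t$ [5,6]. Since $t\gtrsim1/\eta$, this is exponential in $1/\eta$.

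The static problem is better understood. A gapped ground state obeys an area law [7,8] and can be found in polynomial time as a matrix product state (MPS) [9]. Low-lying states of $N$ sites can be found in time $N^{O(\log N)}$, if one assumes that there are only polynomially many [10]. A local ansatz has been justified for an isolated one-particle band and used variationally for two particles [11]. Polynomial-time dynamics was recently proved for an impurity in a gapped bath of free fermions [12], where the bath quanta can be counted directly. A general interacting chain has no such particle number.

In this paper we find a substitute for it. We prove that a state of bounded energy differs from the ground states in only a bounded number of short stretches. This gives an explicit basis, in which the Green's function follows from static overlaps and one linear system. No assumption is made on the number or nature of the excited states.

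We consider open chains of $N$ sites of dimension $d$,

$$H=\sum_{x=1}^{N-1}h_x-E_0,\qquad \|h_x\|\le1, \tag{1}$$

where $h_x$ acts on sites $x,x+1$ and $E_0$ sets the ground energy to zero. To allow for broken symmetry, we are given $g$ Hamiltonians $H_1=H,H_2,\dots,H_g$ of this form. They differ only in the two end terms, which select a phase. For a single phase $g=1$. We assume the following, with constants independent of $N$.

**(i)** Each $H_a$ has a unique ground state $\Omega_a$ and a gap of at least $\Delta$. We write $\Omega=\Omega_1$, and $\rho^a_I$ for the reduced state of $\Omega_a$ on $I$.

**(ii)** If $g>1$, the phases are locally distinct. For some $r$, any $r$ consecutive sites at distance at least $r$ from the ends carry an observable of norm at most one whose $g$ expectation values differ pairwise by at least $1/r$.

**(iii)** There is no other phase. For every $w$ and $\theta>0$ there is a $\kappa$ with the following property. If ${\rm Tr}\,\rho H\le E$, then in any interval of at least $\kappa(1+E)$ sites, all but a fraction $\theta$ of the windows $W$ of $w$ consecutive sites satisfy $\|\rho_W-\sum_ap_a\rho^a_W\|_1\le\theta$ for some probabilities $p_a=p_a(W)$. We call such windows good.

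For uniform chains we show below that (ii) and (iii) follow from a standard condition.

**(T)** Apart from the end terms, all $h_x$ are equal, and (i) holds for $N$ in an arithmetic progression. The translation-invariant ground states of the infinite chain are the mixtures of $g$ distinct pure translation-invariant states $\sigma_a$. If $g>1$, then $\Omega_a$ tends locally to $\sigma_a$ far from the ends, uniformly in $N$.

Longer finite ranges and periodic order are included by grouping sites. Let $A,A'$ have norm at most one, each acting on a bounded number of adjacent sites. The quantities of interest are

$$G_{AA'}(z)=\langle\Omega|A(H-z)^{-1}A'|\Omega\rangle,\qquad S_\eta(q,\omega)=\frac1\pi{\rm Im}\sum_xe^{-iqx}G_{A_xA_0}(z),$$

with $z=\omega+i\eta$. In the second formula the $A_x$ are translates of an observable of zero mean, in the state $\sigma_1$ of the infinite chain. Let $P_E$ project on energies at most $E$.

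**Theorem 1.** *Assume (i)–(iii). Fix $E\ge0$ and $s>0$, and let $k=g(\lfloor E/\Delta\rfloor+1)$. For every $0<\delta<1$, the projector $F$ constructed below satisfies*

$$\|(1-F)P_E\|\le\delta,\qquad {\rm rank}\,F\le CN^{k-1}(N/\delta)^s. \tag{2}$$

*In particular $H$ has at most $N^{k-1+o(1)}$ levels of energy at most $E$.*

For $g=1$ the exponent is optimal, since independent spins with gap $\Delta$ have at least $\binom N{\lfloor E/\Delta\rfloor}$ such levels.

**Theorem 2.** *Fix $\omega_0\ge0$ and $s>0$, and let $k=\max\{2,\,g(\lfloor\omega_0/\Delta\rfloor+1)\}$. Let $\omega\le\omega_0$ and $0<\eta,\varepsilon<1$. Under (i)–(iii), a deterministic algorithm computes $G_{AA'}(z)$ to within $\varepsilon$ in*

$$C\,(N^{C_0}+N^{3k})\,(\eta\varepsilon)^{-s} \tag{3}$$

*operations. Under (T), it computes $S_\eta(q,\omega)$ of the infinite chain to within $\varepsilon$ in*

$$C\,(\eta^{-C_0}+\eta^{-3k})\,\varepsilon^{-s} \tag{4}$$

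*operations. The exponent $C_0$ depends only on $d$ and $\Delta$.*

**Theorem 3.** *If (iii) is dropped, computing $G_{AA}(\omega+i\eta)$ to constant accuracy, at a fixed $\omega$ and with $1/\eta$ polynomial in $N$, is BQP-hard. This holds even for $g=1$ and a product ground state.*

Throughout, $C$ and $c$ are positive constants that may depend on the constants in the assumptions and on $E,\omega_0,s$. They never depend on $N,\delta,\eta,\varepsilon$ or on lengths of intervals. The algorithm is supplied with these constants. We count arithmetic operations and treat matrix diagonalization as a routine of cubic cost.

We use four known facts, which hold for each $H_a$. The first is the Lieb–Robinson bound [13]. Let $B$ act on an interval, let $B(t)=e^{iHt}Be^{-iHt}$, and let $\tilde B(t)$ be evolved only with the bonds within distance $m$ of the interval. Then, for a constant $v$,

$$\|B(t)-\tilde B(t)\|\le C\|B\|e^{v|t|-m}. \tag{5}$$

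Second, operators of norm one on opposite sides of a window of $w$ sites have connected ground-state correlation at most $Ce^{-cw}$ [13]. Third, the Schmidt weights $\lambda_1\ge\lambda_2\ge\cdots$ of the ground state across any cut obey [8]

$$\sum_{j>\chi}\lambda_j\le C_p\,\chi^{-p}\quad\text{for every }p. \tag{6}$$

Truncating at two cuts gives (6) also for the eigenvalues of $\rho^a_I$ on any interval, so their entropy is bounded. Fourth, $\|e^{\beta H}Oe^{-\beta H}\|\le C_\beta\|O\|$ for every $\beta$, if $O$ acts on a bounded number of adjacent sites [14].

Our first step is to show that separated disturbances each cost energy. Fix $\zeta>0$. For an interval $J$, let $\Pi_J$ project on the eigenvectors of $\sum_a\rho^a_J$ with eigenvalue at least $\tau$. By (6) we can choose $\tau>0$, independent of $J$ and $N$, so that

$$\|(1-\Pi_J)\Omega_a\|^2\le\zeta. \tag{7}$$

Since $\tau\Pi_J\le\sum_a\rho_J^a$, every operator $B$ on $J$ satisfies

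$$\|B\Pi_J\|^2\le\tau^{-1}\sum_a\|B\Omega_a\|^2. \tag{8}$$

*Let $J_1,\dots,J_{gn}$ be intervals separated from each other and from the ends by at least a constant $l_0(\zeta,E')$. If a unit vector $\phi$ has mean energy at most $E'$ and $\|\Pi_{J_j}\phi\|^2\le\zeta$ for all $j$, then*

$$E'\ge n(\Delta-C\zeta), \tag{9}$$

*with $C$ independent of $\zeta$, $n$ and $E'$.*

We prove this by moving the disturbances into $n$ auxiliary chains, where each must pay the gap.

Consider one ground state $\Omega_a$ and a window $W$ of $w$ sites, with left and right complements $L,R$. Project $L$ on its first $\chi$ Schmidt vectors, and apply the correlation bound to each of the $\chi^2$ matrix units. With (6) and a suitable $\chi$ this gives

$$\|\rho^a_{LR}-\rho^a_L\otimes\rho^a_R\|_1\le C\chi^2e^{-cw}+C/\chi\le Ce^{-c'w}. \tag{10}$$

As in Ref. [15], we combine this decoupling with Uhlmann's theorem. Take two copies, $\Psi=\Omega_a\otimes\Omega_a$, and let $S_W$ exchange their parts $R$. By (10), $\Psi$ and $S_W\Psi$ nearly agree outside the two copies of $W$. Hence there is a unitary $U_W$ on those two copies such that $T_W=U_WS_W$ obeys $\|T_W\Psi-\Psi\|\le Ce^{-cw}$.

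Put $\mathbf H=H_a\otimes1+1\otimes H_a$ and $X_W=T_W^\dagger\mathbf HT_W-\mathbf H$. A bond that does not touch $W$, summed over both copies, commutes with $T_W$. So $X_W$ has norm at most $Cw$ and acts on the two copies of $\bar W$, the window enlarged by one site on each side. Since $\mathbf H\Psi=0$,

$$\|X_W\Psi\|^2=\langle T_W\Psi-\Psi|\mathbf H^2T_W\Psi\rangle\le Ce^{-cw}\,\big\|([\mathbf H,X_W]+X_W^2)\Psi\big\|\le Cw^2e^{-cw}. \tag{11}$$

Let $W'$ lie to the right of $W$, with $\bar W$ and $\bar W'$ disjoint. The unitary $T_{W'}T_W$ acts only on the stretch from $W$ to $W'$, and it exchanges the two copies between the windows. It changes $\mathbf H$ by $X_W+X'_{W'}$, where the prime on $X$ exchanges the copies. The operator $X'_{W'}$ also obeys (11). Since the ends are untouched, the change is the same when the first copy has Hamiltonian $H$ instead of $H_a$.

For $g>1$ we must also read off the phase in a window. Measure about $\sqrt w$ of the observables in (ii), spaced about $\sqrt w$ apart in $W$. Report the $a$ whose vector of means is nearest to the vector of outcomes. By (10), the outcomes in $\Omega_a$ are independent up to an error $Cwe^{-c\sqrt w}$. Hoeffding's inequality then shows that the resulting projectors $Q_a$ obey $\|(1-Q_a)\Omega_a\|\le Ce^{-c\sqrt w}$. For $g=1$ put $Q_1=1$.

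Now divide the $J_j$ into $n$ consecutive groups of $g$. For each group choose $g+1$ windows $W$: one before it, one after it, and one in each of its gaps. For large $l_0$, (iii) lets us take all the $\bar W$ good for $\rho=|\phi\rangle\langle\phi|$, mutually disjoint and away from the ends, with different groups occupying disjoint stretches. Measure the phase in every window. Then

$$\|Q_a\rho_{\bar W}Q_a-p_a\rho^a_{\bar W}\|_1\le\theta'\equiv\theta+Ce^{-c\sqrt w}, \tag{12}$$

so each measurement changes the mean energy by at most $Cw\theta'$.

In each group two windows $W,W'$ report the same phase $a$. Introduce for that group an auxiliary chain in the state $\Omega_a$, with Hamiltonian $H_a$, and apply $T_{W'}T_W$. Whether a window is used depends on the other outcomes. We therefore bound $X_W$ by the positive operator $|X_W|$ and sum over all outcomes. The mean energy change at $W$ is then at most

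$$\sum_a{\rm Tr}\big[(Q_a\rho_{\bar W}Q_a\otimes\rho^a_{\bar W})\,|X^a_W|\big]\le Cw\theta',$$

by (11) and (12), where $X_W^a$ is the operator built from $\Omega_a$. The same holds for $X'$. Choose $w$, and then $\theta$, so that $w\theta'\le\zeta$. The final mean energy of all the chains is at most $E'+Cn\zeta$.

Each auxiliary chain has received the content of at least one interval $J$ of its group. By (7), $|\Omega_a\rangle\langle\Omega_a|\le2\Pi_J+2\zeta$, and so $H_a\ge\Delta(1-2\zeta-2\Pi_J)$. The measurements commute with all the $\Pi_{J_j}$. Averaged over outcomes, the transferred $\Pi_J$ therefore has expectation at most $g\zeta$. Each auxiliary chain thus has mean energy at least $\Delta[1-2(g+1)\zeta]$. The original chain has nonnegative energy, and (9) follows.

Our second step turns this estimate of mean values into an exponentially accurate statement. It is a lattice form of the idea, due to Haag, Swieca and Araki [16], that a state of bounded energy can trigger only boundedly many separated detectors.

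*Let $E<n\Delta$ and $k\ge gn$. Let $B_1,\dots,B_k$ have norm at most one and act on intervals of any length, separated from each other and from the ends by at least $l$ sites. If $\|B_j\Omega_a\|\le e^{-l}$ for all $j$ and $a$, then*

$$\|B_1\cdots B_kP_E\|\le Ce^{-cl}. \tag{13}$$

It suffices to treat $k=gn$ and large $l$. Put $\gamma=(n\Delta-E)/4$, and fix $\zeta$ so that $nC\zeta<\gamma$ in (9). We use a Gaussian filter, as in Ref. [7]. Let $f$ be the indicator of $[-\gamma,E+\gamma]$ convolved with a normalized Gaussian of variance $1/l$. Then

- $f\ge1/2$ on $[0,E]$;
- $f(x)\le e^{-l(x-E-\gamma)^2/2}$ for $x\ge E+\gamma$;
- $f(x)=\int\hat f(t)e^{ixt}dt$ with $|\hat f(t)|\le Ce^{-t^2/2l}$.

Write $B=B_1\cdots B_k$ and $\phi=f(H)B^\dagger\xi$, for an arbitrary unit vector $\xi$. The second property gives

$$\langle\phi|(H-E-2\gamma)|\phi\rangle\le Ce^{-cl}. \tag{14}$$

Let $J_j$ be the $\lfloor l/3\rfloor$-neighborhood of the interval of $B_j$. For $|t|\le l/6v$, Eq. (5) approximates $B_j(t)$ to within $Ce^{-l/6}$ by an operator $\tilde B_j(t)$ on $J_j$. The same operator approximates the evolution under every $H_a$, so $\|\tilde B_j(t)\Omega_a\|\le Ce^{-l/6}$. Since the $B_j$ commute, (8) yields

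$$\|\Pi_{J_j}e^{iHt}B^\dagger\|\le\|B_j(t)\Pi_{J_j}\|\le Ce^{-l/6}.$$

Integrating against $\hat f$, whose weight at larger $|t|$ is exponentially small, we get

$$\|\Pi_{J_j}\phi\|^2\le Ce^{-cl}. \tag{15}$$

Suppose $\|\phi\|^2$ exceeded the right sides of (14) and (15) by a factor $1/\min(\zeta,\gamma)$. Then $\phi/\|\phi\|$ would meet the conditions of (9) with $E'=E+3\gamma=n\Delta-\gamma$, a contradiction. Hence $\|f(H)B^\dagger\|\le Ce^{-cl}$. Finally $\|P_EB^\dagger\|\le2\|f(H)B^\dagger\|$, which proves (13).

Our third step prepares the two ingredients of the basis. Fix a small $s_1>0$, and let $l\ge\ln N$ be large.

The first ingredient is an MPS $\tilde\Omega_a$ within $e^{-l}$ of each $\Omega_a$, with bond dimension $\chi\le e^{s_1l}$. Huang's deterministic algorithm [9] reaches any inverse-polynomial accuracy in time polynomial in $N$. We improve its output by iterative refinement, described here for $H$.

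Let $\lambda=1/(40N)$. The function $(1-e^{-mx^2})/x$ is the average of $i\int_0^Te^{-ixt}dt$ over a centered Gaussian $T$ of variance $2m$. Take $m=C\ln N$. To inverse-polynomial accuracy only times $|t|\le C\ln N$ matter. For these, $e^{-iHt}$ is approximated by a computable matrix product operator of polynomial bond dimension [5]. Discretizing the integral gives such an operator $M$, with $\|M\|\le C\sqrt m$ and $\|(1-MH)\xi\|\le\lambda\|\xi\|$ for all $\xi\perp\Omega$.

Let $\psi=\psi_0+\xi$ be a unit vector, with $\psi_0\parallel\Omega$ and $\xi\perp\Omega$. Its energy is $e_\psi\le2N\|\xi\|^2$. Then

$$\psi-M(H-e_\psi)\psi=\psi_0+(1-MH)\xi+e_\psi M\psi$$

is within $2\lambda\|\xi\|$ of $\psi_0$, provided $\|\xi\|\le\lambda/(2N\|M\|)$. Truncate this vector to bond dimension $\chi$ and normalize it. The squared truncation error is at most twice the sum of the discarded weights over all cuts [17]. By (6), the new error is at most $\|\xi\|/2+C_p\sqrt N\chi^{-p/2}$. With $p$ large, $O(l)$ rounds reach accuracy $e^{-l}$. The cost is $l\chi^3$ times a polynomial in $N$ whose degree depends only on $d$ and $\Delta$.

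The second ingredient is a small space for each stretch $Z$ of at most $2l$ sites. Cut $Z$ into blocks of $b$ sites, the last possibly shorter. Let $H_Z$ be the sum of the bonds inside the blocks, shifted to have lowest eigenvalue zero. Let $R_Z$ project on $H_Z\le\alpha l$. Its range is spanned by products of block eigenvectors, which can be listed directly. We claim that constants $\alpha$, $b$ and $\beta=2/\alpha$ can be chosen so that

$${\rm rank}\,R_Z\le e^{s_1l},\qquad\|(1-R_Z)\psi\|\le Ce^{-l}\|e^{\beta H}\psi\|\quad\text{for all }\psi. \tag{16}$$

Let $V$ be the sum of the $m\le2l/b+2$ bonds between blocks and at the edges of $Z$. Then $H-V=H_Z+H_{\rm out}$, where $H_{\rm out}\ge-m$ acts outside $Z$.

For the rank we may suppose $|Z|\ln d>s_1l$. Take the maximally mixed state on the range of $R_Z$, tensored with the reduced state of $\Omega$ outside $Z$. Its energy is at most $\alpha l+2m\le2\alpha l$, if $b\ge8/\alpha$ and $l$ is large. Given $w$ and $\theta$, condition (iii) applies to $Z$ once $\alpha$ is small. Some tiling of $Z$ by windows, omitting at most $2w$ sites, then has at most a fraction $\theta$ of bad windows. A good window has entropy at most $C+\theta w\ln d$, by (6) and Fannes' inequality. Subadditivity gives

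$$\ln{\rm rank}\,R_Z\le2l\,(C/w+2\theta\ln d)+2w\ln d.$$

We choose $w$ and $\theta$ so that this is at most $s_1l$ for large $l$, and then fix $\alpha$.

The second part of (16) is an energy truncation of the kind used in Refs. [8,18]. Gronwall's inequality and the fourth fact give

$$\|e^{\beta(H-V)}e^{-\beta H}\|\le\exp\int_0^\beta\|e^{yH}Ve^{-yH}\|\,dy\le e^{C'_\beta m}.$$

Therefore

$$\|(1-R_Z)\psi\|\le e^{-2l}\|e^{\beta H_Z}\psi\|\le e^{-2l+(\beta+C'_\beta)m}\|e^{\beta H}\psi\|.$$

Choosing $b$ last, and large, proves (16).

Our fourth step assembles the basis. Restrict the tensors of each $\tilde\Omega_a$ to an interval $[x,y]$, and let the two open bond indices take all values. Let $K_{[x,y]}$ project on the span of these at most $g\chi^2$ vectors, and put $K_{[x,x-1]}=1$. These spaces are nested, like the kept spaces of DMRG. Hence

$$D_{[x,y]}=K_{[x,y-1]}\otimes1-K_{[x,y]}$$

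is a projector on $[x,y]$, of rank at most $dg\chi^2$. It annihilates each $\tilde\Omega_a$, so $\|D_{[x,y]}\Omega_a\|\le e^{-l}$. Moreover

$$1=K_{[x,N-l]}+\sum_{y=x}^{N-l}D_{[x,y]} \tag{17}$$

is an orthogonal decomposition.

Read (17) as a measurement that scans the chain, starting at $x=l+1$. On the outcome $K$, stop. On the outcome $D_{[x,y]}$, record a defect at $y$, skip $l$ sites, and repeat from $x=y+l+1$. Stop also when $x>N-l$ or when $k$ defects have been recorded. The possible records define mutually orthogonal projectors that sum to one. At most $N^j$ records have $j$ defects.

Discard the records with $k$ defects. In every other record, the unexamined sites form at most $k+1$ stretches $Z$, each of at most $2l$ sites. Replace the identity on each of them by $R_Z$, and let $F$ be the sum of the resulting projectors. Then

$${\rm rank}\,F\le kN^{k-1}(dg\chi^2)^ke^{(k+1)s_1l}\le CN^{k-1}e^{(3k+1)s_1l}. \tag{18}$$

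By orthogonality, every vector $\psi$ satisfies

$$\|(1-F)\psi\|^2\le N^k\max\|D_1\cdots D_k\psi\|^2+k(k+1)N^{k-1}\max_Z\|(1-R_Z)\psi\|^2, \tag{19}$$

where the first maximum runs over the discarded records.

The factors $D_j$ of a discarded record meet the conditions of (13). With (16) we obtain $\|(1-F)P_E\|\le CN^{k/2}e^{-cl}$, where $c$ does not depend on $s_1$. We may thus take $l=\lceil C_1\ln(N/\delta)+C\rceil$ with $C_1$ independent of $s_1$. Choosing $s_1$ small turns (18) into (2). For $\delta<1$ the projector $F$ is injective on the range of $P_E$, which bounds the number of levels. This proves Theorem 1.

We now bound the error of the Green's function. The correction vector $u=(H-z)^{-1}A'\Omega$ has components of high energy, but for $k\ge2$ the same $F$ captures it. Choose $E$ with $\omega_0<E<(\lfloor\omega_0/\Delta\rfloor+1)\Delta$. For any $T\ge0$,

$$u=e^{-i(H-z)T}u+i\int_0^Te^{izt}A'(-t)\Omega\,dt. \tag{20}$$

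Let $t_1=4/(E-\omega_0)$. Average (20) over $T$ distributed as the sum of $m=\lfloor l/(6vt_1)\rfloor$ independent uniform variables on $[0,t_1]$.

The average of $e^{-i(x-z)T}$ has modulus at most one for all $x$, and at most $2^{-m}$ for $x\ge E$. So the first term has norm at most $1/\eta$ and lies within $2^{-m}/\eta$ of the range of $P_E$, where (13) applies.

In the second term $t\le l/6v$. By (5), $A'(-t)$ is within $Ce^{-l/6}$ of an operator on fewer than $l$ adjacent sites. This operator overlaps at most one factor of a discarded record. Another factor commutes with it and reduces $\Omega$ to norm at most $e^{-l}$.

Together these give $\|D_1\cdots D_ku\|\le Ce^{-cl}/\eta$. The fourth fact gives $\|e^{\beta H}u\|\le C_\beta/\eta$. By (16) and (19), a choice of $l$ of the same form as before yields $\|(1-F)u\|\le\delta/\eta$.

The algorithm solves

$$(FHF-z)\,u_F=FA'\Omega \tag{21}$$

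in the range of $F$. Since $(FHF-z)(u_F-Fu)=FH(1-F)u$ and $\|H\|\le2N$,

$$\big|G_{AA'}(z)-\langle\Omega|A|u_F\rangle\big|\le(1+2N/\eta)\,\delta/\eta. \tag{22}$$

Using $\tilde\Omega_1$ in place of $\Omega$, and its energy in place of $E_0$, adds at most $CNe^{-l}/\eta^2$. It suffices to take $\delta=c\varepsilon\eta^2/N$.

Orthonormal bases for the ranges of $K$ and $D$ are found site by site from the MPS tensors. The range of $F$ therefore has an explicit orthonormal basis of MPS with bond dimension $O(\chi^2)$. Each entry of (21) is a static overlap, costing $N\,{\rm poly}(\chi)$ operations. Solving the system costs $O(({\rm rank}\,F)^3)$. Apart from the ground states, the total is $(N^{2k-1}+N^{3k-3})$ times an arbitrarily small power of $N/\eta\varepsilon$. This proves (3).

We turn to uniform chains and assume (T). Distinct states $\sigma_a$ have distinct means for some local observable, which gives (ii).

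For (iii), we first prove the statement with $\sigma_a$ in place of $\rho^a$. Suppose it fails for some $w$ and $\theta$. Then there are states $\rho$ of energy at most $E$ and intervals $I$ with $|I|/(1+E)\to\infty$, in which a fraction $\theta$ of the windows are at distance at least $\theta$ from all mixtures of the $\sigma_a$. Replacing $\rho$ inside $I$ by a ground state of the bonds in $I$ cannot make the total energy negative. So the energy of $\rho$ in $I$ exceeds the minimum by at most $E+C$.

The uniform distribution on the translates of $\rho$ over $I$ has a weak limit point. It is a probability measure $\mu$ on states of the infinite chain. Its barycenter is translation invariant and has minimal energy density. It is therefore a ground state [19], and hence a mixture of the $\sigma_a$. Distinct pure translation-invariant states are inequivalent, so their mixtures form a closed face of the state space. A measure with barycenter in a closed face is supported on that face. But $\mu$ gives weight at least $\theta$ to the closed set of states whose $w$-site restriction is at distance at least $\theta$ from these mixtures. This is a contradiction.

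For $g>1$, the convergence in (T) lets us replace $\sigma_a$ by $\rho^a$. For $g=1$, we apply the statement just proved to $\Omega$ as well. This gives (iii).

It remains to bound finite-size effects. Let $O$ be an observable of norm at most one on an interval of any length. Place it in two finite chains of phase 1, at distance at least $2l$ from their ends, and call their ground states $\Omega,\Omega'$. We claim that

$$\nu=\langle\Omega'|O|\Omega'\rangle-\langle\Omega|O|\Omega\rangle\quad\text{obeys}\quad|\nu|\le Ce^{-cl}. \tag{23}$$

Average $O(t)-\langle\Omega|O|\Omega\rangle$ over a centered Gaussian $t$ of variance $l$. By (5), the result is exponentially close, in both chains, to the same Hermitian operator $B$ on the $l$-neighborhood $J$ of the interval. The two gaps give $\|B\Omega\|\le Ce^{-cl}$ and $\|(B-\nu)\Omega'\|\le Ce^{-cl}$. Build $\Pi_J$ from $\Omega$ alone. Then (8) gives $|\nu|\,\|\Pi_J\Omega'\|\le Ce^{-cl}$.

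For large $l$, on each side of $J$ there is a window where both states are close to $\sigma_1$. The proof of (9) therefore applies to $\Omega'$, with one auxiliary chain in the state $\Omega$, no measurement, and $E'=0$. For small $\zeta$ it excludes $\|\Pi_J\Omega'\|^2\le\zeta$. This proves (23). Letting the second chain grow, we may replace $\Omega'$ by $\sigma_1$.

Now write $G_{A_xA_0}(z)=i\int_0^\infty e^{izt}\langle A_x(t)A_0\rangle dt$. By (5) and the decay of correlations, $|\langle A_x(t)A_0\rangle|\le C\min(1,e^{Ct-c|x|})$. To accuracy $\varepsilon$ we may therefore restrict to $t\le T=C\eta^{-1}\ln(2/\eta\varepsilon)$ and $|x|\le CT$. By (5) and (23), a chain of $N=O(T)$ sites reproduces these correlations to within $Ce^{-cT}$. Computing the $O(N)$ Green's functions to accuracy $c\varepsilon/N$ gives (4). This completes the proof of Theorem 2.

As an application, consider the $S=1$ Heisenberg antiferromagnet, one of the models suggested in Ref. [1]. Two recent preprints, which rest on computer-assisted estimates, supply (T) with $g=1$. Odd open chains of at least 1921 sites, with a field $3/5$ at both ends, have a unique ground state and a gap above $(\log10)/392$ [20,21]. The translation-invariant ground state of the infinite chain is unique and pure [21]. Given these results, its structure factor can be computed in time polynomial in $1/\eta$ and subpolynomial in $1/\varepsilon$. This holds in any fixed frequency range, including the multimagnon continua.

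Finally we prove Theorem 3. Hardness is known for other versions of the structure factor problem [22]; here the chain is gapped and the state is its ground state. We place a moving clock, of the type introduced in Ref. [23], inside a bubble of a competing phase.

A site holds a blank $\circ$, a qubit $\square$, or one of three heads. The head $\star$ holds no qubit, $\triangleleft$ holds one, and $\triangleright$ holds two, of which one is being carried. For a circuit on $m\ge3$ qubits, use the following rules.

1. $\star\circ\to\square\star$ writes a qubit $|0\rangle$, for $\star$ at sites $2,\dots,m-1$.
2. $\star\circ\circ\to\square\triangleleft\circ$ writes $|00\rangle$, for $\star$ at site $m$.
3. $\square\triangleleft\to\triangleleft\square$ leaves the qubits in place.
4. $\circ\triangleleft\square\to\circ\circ\triangleright$ picks up the first qubit.
5. $\triangleright\square\to\square\triangleright$ moves the carried qubit with the head.
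6. $\triangleright\circ\circ\to\square\triangleleft\circ$, for $\triangleright$ at $x>m$, deposits the carried qubit at $x+1$ and applies a gate $U_x$ to the last two qubits.

Start from a single $\star$ at site 2. Each round moves the first qubit to the back and applies a gate of our choice, so any circuit can be run with polynomial overhead. Arrange that the last round carries the output qubit. In that round replace $U_x$ by the projector on output 1, and omit rule 3 on the bond $(x,x+1)$. Amplify the circuit so that its error is exponentially small.

Each rule at each position defines a partial isometry $Y$. Put

$$H=\sum_Y(Y+Y^\dagger)+2N_{\rm head}+N_{\rm wall},$$

where $N_{\rm wall}$ counts adjacent pairs of a blank and a nonblank site, with sites $0$ and $N+1$ counted as blank. In any configuration, a head belongs to at most one left side and one right side of a rule. Since $Y+Y^\dagger\ge-Y^\dagger Y-YY^\dagger$, we get $H\ge N_{\rm wall}$. The blank chain has energy zero. It is thus the unique ground state, with a gap of at least 2. Grouping sites and rescaling brings $H$ to the form (1).

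Let $A=|\star\rangle\langle\circ|+{\rm h.c.}$ at site 2. Every state in the history of $A\Omega$ has one head and two walls, and is coupled only to its predecessor and successor. Up to an exponentially small error, the span of the history is invariant, and $H-4$ acts on it as the adjacency matrix of a path. The path has a known number $L_0$ of vertices if the circuit rejects, and $L_0+1$ if it accepts.

A path of $L$ vertices has levels $2\cos\frac{\pi j}{L+1}$, with weights $\frac2{L+1}\sin^2\frac{\pi j}{L+1}$ on its first vertex. For odd $L$ there is a zero level of weight $2/(L+1)$. For even $L$ all levels have modulus at least $2/(L+1)$. Take $\eta=(L_0+2)^{-2}$. Up to exponentially small corrections, ${\rm Im}\,G_{AA}(4+i\eta)$ is at least $2(L_0+2)$ for odd $L$ and at most $1/4$ for even $L$. Its value decides the computation, which proves Theorem 3.

To summarize, static ground-state data suffice to compute the dynamics of a gapped chain with finitely many phases. At any fixed frequency the cost is polynomial in the inverse resolution, and the error is bounded by (22). For general inhomogeneous chains, the condition on the phases cannot be dropped unless quantum computers can be simulated efficiently. The results are asymptotic: the constants are not explicit, the degree of the polynomial grows with $\omega/\Delta$, and we report no numerical tests. Gapless chains, including the $XY$ and spin-1/2 Heisenberg models treated in Ref. [1], are not covered.

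---

[1] H. Pang, H. Akhlaghpour and M. Jarrell, arXiv:cond-mat/9502091.

[2] S. R. White, Phys. Rev. Lett. **69**, 2863 (1992).

[3] K. Hallberg, Phys. Rev. B **52**, R9827 (1995); T. D. Kühner and S. R. White, Phys. Rev. B **60**, 335 (1999); E. Jeckelmann, Phys. Rev. B **66**, 045114 (2002).

[4] G. Vidal, arXiv:quant-ph/0310089; A. Holzner *et al.*, arXiv:1101.5895.

[5] T. J. Osborne, arXiv:quant-ph/0508031.

[6] D. Kim *et al.*, arXiv:2509.12014.

[7] M. B. Hastings, arXiv:0705.2024.

[8] I. Arad, A. Kitaev, Z. Landau and U. Vazirani, arXiv:1301.1162; Y. Huang, arXiv:1403.0327. Equation (6) follows from the latter's $N$-independent bound on every Rényi entropy of positive order.

[9] Z. Landau, U. Vazirani and T. Vidick, Nature Phys. **11**, 566 (2015); Y. Huang, arXiv:1406.6355, Theorem 1.

[10] I. Arad, Z. Landau, U. Vazirani and T. Vidick, arXiv:1602.08828.

[11] J. Haegeman *et al.*, arXiv:1305.2176; L. Vanderstraeten, F. Verstraete and J. Haegeman, arXiv:1506.01008.

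[12] A. Trowbridge, arXiv:2612.39674.

[13] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972); M. B. Hastings and T. Koma, Commun. Math. Phys. **265**, 781 (2006). For prefactors depending only on the boundaries of the supports, see B. Nachtergaele and R. Sims, arXiv:0712.3318.

[14] H. Araki, Commun. Math. Phys. **14**, 120 (1969); D. Pérez-García and A. Pérez-Hernández, Commun. Math. Phys. **399**, 929 (2023).

[15] F. G. S. L. Brandão and M. Horodecki, arXiv:1206.2947.

[16] R. Haag and J. A. Swieca, Commun. Math. Phys. **1**, 308 (1965); H. Araki and R. Haag, Commun. Math. Phys. **4**, 77 (1967).

[17] F. Verstraete and J. I. Cirac, Phys. Rev. B **73**, 094423 (2006).

[18] I. Arad, T. Kuwahara and Z. Landau, J. Stat. Mech. 033301 (2016).

[19] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997), Sec. 6.2.7.

[20] OpenAI, *A boundary-field gap for the spin-one Heisenberg chain*, preprint (2026), github.com/openai/math.

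[21] H. Tasaki, arXiv:2610.34330. For uniqueness in finite volume, see also arXiv:2609.34119, Sec. 2.4.

[22] M. L. Baez *et al.*, arXiv:1912.06076.

[23] D. Aharonov, D. Gottesman, S. Irani and J. Kempe, Commun. Math. Phys. **287**, 41 (2009).
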